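\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\DX}{\mathsf D_X}
\newcommand{\DY}{\mathsf D_Y}
\newcommand{\bdd}{\mathrm{bdd}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Solitary waves and waveless ships]{Nonexistence of three-dimensional deep water solitary waves with vorticity, and of waveless ships}
\author{Claude}
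\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B60, 35B40, 35R35, 76B15, 76B20, 76B25}
\keywords{localized vorticity, deep water, solitary water waves, Kelvin wake}

\begin{document}

\begin{abstract}
We study steady gravity waves with nonzero speed on infinitely deep water in three dimensions. We prove that a flow which is smooth and irrotational outside a compact set, and which decays like $|x|^{-1-\varepsilon}$, vanishes identically near infinity. Nothing is assumed inside the compact set except conservation of mass. The corresponding statement for the linearized equations is false.

It follows that there are no such solitary gravity waves, whatever their vorticity or amplitude. It also follows that no bounded ship, submarine, or pressure distribution can travel steadily without a wake in the exact nonlinear theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

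\section{Introduction}

Consider a disturbance that moves with constant horizontal velocity $c\ne0$ through a three-dimensional ocean of infinite depth. Write $x=(x',z)\in\R^2\times\R$. In the moving frame the water fills
\[
\Omega=\{x: z<\eta(x')\},
\]
and its velocity $u$ and pressure $P$ solve
\begin{subequations}\label{euler}
\begin{alignat}{2}
(u-c)\cdot\nabla u+\nabla P+ge_3=0,\quad \nabla\cdot u&=0&\qquad&\text{in }\Omega,\\
(u-c)\cdot N=0,\quad P&=0&&\text{on }\partial\Omega.
\end{alignat}
\end{subequations}
Here $g>0$ is the acceleration of gravity and $N$ is the outward normal. There is no surface tension.

At every speed there are linear waves that keep pace with the disturbance, and they normally form a Kelvin wake behind it. This paper is concerned with whether the wake can ever be absent. The question has two classical forms. Is there a \emph{solitary wave}, that is, a solution of \eqref{euler} that decays in every direction? Is there a \emph{waveless ship}?

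For irrotational flow the first question has been answered. In two dimensions, deep water solitary gravity waves were excluded by Hur \cite{hur} and by Ifrim and Tataru \cite{it}. In three dimensions, Craig \cite{craig} excluded waves of pure elevation or depression, and Wheeler \cite{wheeler} found the asymptotic form that any wave would have. Very recently Lokharu and Nilsson \cite{ln} proved nonexistence by means of an anisotropic Pohozaev identity. With surface tension, on the other hand, three-dimensional solitary waves do exist \cite{bgw}.

Much less is known with vorticity. Shatah, Walsh, and Zeng \cite{swz} constructed two-dimensional capillary-gravity waves that carry a vortex. Wahl\'en \cite{wahlen} proved that three-dimensional traveling waves cannot have nonzero constant vorticity. Chen, Walsh, and Wheeler \cite{cww} showed that a deep water solitary wave with localized vorticity is a dipole at infinity and has no excess mass. Their work leaves open whether such waves exist in three dimensions. The identity of \cite{ln} does not decide this, since it acquires an indefinite term from the vortical region.

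The second question has mostly been studied in approximate models. Krein proved that no ship of finite size has zero wave resistance in Michell's thin-ship theory; see \cite{kostyukov,wehausen}. The linearized equations nevertheless admit many wave-free singularities \cite{wehausen}. Two-dimensional hulls at low speed are treated asymptotically in \cite{tcv}. Keeler, Binder, and Blyth \cite{kbb} found wave-free forcings for the Kadomtsev--Petviashvili equation and raised the same question for the Euler equations.

We answer both questions with one theorem about the flow near infinity.

\subsection{Notation}
We write $\jb{x}=(1+|x|^2)^{1/2}$ and $r=|x'|$. Primes denote horizontal components, and $\hat G(k)=\int e^{-ik\cdot x'}G\,dx'$. For $k\in\mathbb C^2$, $|k|$ is the Hermitian length, whereas $\varrho=\sqrt{k\cdot k}$ is the principal holomorphic branch. The space $C^\infty_\bdd$ consists of smooth functions whose derivatives of each order are bounded.

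We call a flow $(\Omega,u)$ \emph{localized} if there are a ball $B$ centered at the origin, a function $\eta\in C^\infty_\bdd(\R^2)$, and $\varepsilon\in(0,1)$ such that
\begin{equation}\label{decay}
\begin{gathered}
\Omega\setminus B=\{z<\eta(x')\}\setminus B,\qquad u\in C^\infty_\bdd(\overline\Omega\setminus B),\\
\eta=O(|x'|^{-1-\varepsilon}),\qquad u=O(|x|^{-1-\varepsilon}).
\end{gathered}
\end{equation}
This places no restriction on the flow inside $B$. The decay rate is just enough to make $\eta$ square integrable, which a Kelvin wake is not. It is weaker than the rate $|x|^{-2-\varepsilon}$ assumed in \cite{cww}, although we ask for more smoothness in the far field.

\subsection{Statement of results}

\begin{theorem}[Rigidity at infinity]\label{main}
Let $c\neq0$ and let $(\Omega,u)$ be localized. Suppose that
\begin{alignat*}{2}
\nabla\cdot u=0,\quad\nabla\times u&=0&\qquad&\text{in }\Omega\setminus B,\\
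(u-c)\cdot N=0,\quad \tfrac12|u|^2-c\cdot u+g\eta&=0&&\text{on }\partial\Omega\setminus B,
\end{alignat*}
and that $u-c$ has zero flux through $\Omega\cap\partial B_R$ for large $R$. Then $u$ and $\eta$ vanish identically outside a compact set.
\end{theorem}

Our first application makes no hypothesis on the vorticity.

\begin{theorem}[Nonexistence of solitary waves]\label{solitary}
Let $\eta\in C^1(\R^2)$ and $u,P\in C^1(\overline\Omega)$ solve \eqref{euler} with $c\ne0$. If the flow is localized, then $\eta\equiv0$ and $u\equiv0$.
\end{theorem}

The assumption $c\neq0$ is necessary, since Gavrilov's compactly supported steady flow \cite{gavrilov} can be placed beneath a flat surface. By \cite{bgw}, so is the absence of surface tension.

In the second application, the part of $\partial\Omega$ inside $B$ may contain floating or submerged hulls of any shape, and any pressure may be applied to it. Circulation is permitted.

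\begin{theorem}[Nonexistence of waveless ships]\label{ships}
Let $\Omega$ be a connected Lipschitz domain, let $c\ne0$, and let $u\in L^2_{\mathrm{loc}}(\overline\Omega)$ be irrotational. Suppose that $\nabla\cdot u=0$ in $\Omega$ and $(u-c)\cdot N=0$ on $\partial\Omega$ in the weak sense. If the flow is localized and $\frac12|u|^2-c\cdot u+g\eta=0$ on $\partial\Omega\setminus B$, then $\Omega=\{z<0\}$ and $u\equiv0$.
\end{theorem}

\begin{remark}\label{linear}
Theorem~\ref{main} is a statement of Rellich type \cite{rellich}, but it fails for the linearized problem. Take $c=e_1$ and $g=1$, and apply the surface pressure $(\Delta'+\partial_1^4)G$ with $0\ne G\in C_c^\infty(\R^2)$. The linear response is $\hat\eta=|k|(|k|+k_1^2)\hat G$. It is $O(r^{-5})$ and is not compactly supported.
\end{remark}

\begin{remark}
It matters that the forcing is confined to a compact set. One can choose any $\eta\in C_c^\infty$, solve a Neumann problem for $u$, and define $P$ by Bernoulli's law. This gives a wave-free pressure with an algebraic tail.
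\end{remark}

The proof of Theorem~\ref{main} has four steps. In Section~\ref{sec:expansion} we expand the flow at infinity in powers of $r$ and $\log r$. In Section~\ref{sec:analytic} we continue its Fourier transform to complex frequencies. In Section~\ref{sec:far} we use this to restrict the terms of the expansion. The highest powers of $\log r$ then solve a closed, overdetermined system, and in Appendix~\ref{app} we show that this system has no nontrivial solution. Thus the expansion vanishes. In Section~\ref{sec:nonexistence} we conclude that the flow does too.

Several ideas are borrowed. Continuing the wave amplitude analytically along the dispersion curve is the basis of Krein's theorem, and a related argument appears in \cite{gravejat}. Subadditive Fourier weights are familiar from \cite{bl}. The energy estimate uses Alinhac's good unknown as in \cite{lannes}. That nonlinear harmonics should force radiation is the principle behind \cite{sk}, and the divergence found in Appendix~\ref{app} is of the kind first noticed by Kowalevski for the heat equation.

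\section{Asymptotic expansion}\label{sec:expansion}

Until Section~\ref{sec:proofs} we assume the hypotheses of Theorem~\ref{main}. After rotating and rescaling, $c=e_1$ and $g=1$. By interpolation, all derivatives of $\eta$ and $u$ are $O(|x|^{-1-\varepsilon/2})$.

\subsection{Change of variables}
Outside a large ball, $u=\nabla\varphi$ with $\varphi\to0$ at infinity. We cut off $\eta$ and $\varphi$ in a bounded region, so that both are globally smooth and $\|\eta\|_\infty$ is small. Fix $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and pull back $\varphi$ and its gradient $u$ to $\{z<0\}$ by the map $(x',z)\mapsto(x',z+\zeta(z)\eta(x'))$. Keeping the same names, we obtain
\begin{equation}\label{system}
\begin{alignedat}{3}
\nabla\varphi&=u+F^1,&\qquad\nabla\cdot(u+F^2)&=0&\qquad&\text{in }z<0,\\
\eta&=u_1+F^3,&u_3+F^2_3+\partial_1\eta&=0&&\text{on }z=0.
\end{alignedat}
\end{equation}
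Here $F=Q(U,U)+S$, where $U=(u,\eta,\nabla'\eta)$ and $Q$ is the symmetric bilinear form with
\[
Q(U,U)=\Big(u_3\nabla(\zeta\eta),\ \big(\zeta_z\eta u',\,-\zeta\nabla'\eta\cdot u'\big),\ -\tfrac12|u|^2\Big).
\]
The term $S$ is smooth and compactly supported, and it accounts for the cutoffs. The errors in the two equations containing $F^2$ can be written in this form precisely because the net flux is zero.

Fix $d>1$ such that all cutoffs take place in $\{z>1-d\}$. We regard $U$ and $F$ as functions on the slab $\Pi=\R^2\times[-d,0]$. Below it, $\hat\varphi(k,z)=e^{|k|(z+d)}\hat\varphi(k,-d)$.

\subsection{The linear problem}
Put $C=F^1-F^2$ and $f=(F^3-F^1_1)|_{z=0}$, and let
\[
D(k)=\varrho-k_1^2,\qquad I=\int_{-d}^0(\varrho\hat C_3-ik\cdot\hat C')e^{\varrho z}\,dz .
\]
With $\varphi_0=\varphi|_{z=0}$, solving \eqref{system} in $z$ gives
\begin{gather*}
D\hat\varphi_0=I-ik_1\hat f,\qquad \hat\eta=\hat f+ik_1\hat\varphi_0=\frac{ik_1I+\varrho\hat f}{D},\\
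\hat\varphi=e^{\varrho z}\hat\varphi_0+\int_{-d}^0\big(ik\cdot\hat C'-\hat C_3\,\partial_{z'}\big)\frac{e^{\varrho(z+z')}-e^{-\varrho|z-z'|}}{2\varrho}\,dz'.
\end{gather*}
Use the first formula for $\hat\eta$ to express $\eta$, and the second to express $\nabla'\eta$. We find
\begin{equation}\label{symbol}
\hat U=\fm\hat F,\qquad \fm=\fm'+\fm''/D .
\end{equation}
Here $\fm'$ and $\fm''$ are entire functions of $(k,\varrho)$ with values in the bounded operators on $C([-d,0])$, and $\fm''$ vanishes to second order at the origin. For $|\arg\varrho|\le53^\circ$,
\begin{equation}\label{symbolbound}
\|\fm'\|\lesssim1+|k|^2\jb{\varrho}^{-2},\qquad\|\fm''\|\lesssim|k|^2+|k|^3\jb{\varrho}^{-1}.
\end{equation}
For real $k$, they also act on each $C^l([-d,0])$ with polynomial bounds.

\subsection{Asymptotic form of $U$}
Let $\mathcal P$ be the class of smooth functions on $\Pi$ having an asymptotic expansion
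\[
\sum_{j\ge1}\sum_{l\le l_j}r^{-j-2}(\log r)^l\,G_{jl}(\arg x',z)
\]
with smooth coefficients, which may be differentiated termwise. We use the standard description of their Fourier transforms. These are the functions that are of Schwartz class away from $k=0$ and have there an expansion consisting of a constant and terms $|k|^j(\log|k|)^l\,\tilde G_{jl}(\arg k,z)$ with $j\ge1$. The correspondence preserves $j$ and the angular Fourier mode.

\begin{lemma}[Expansion]\label{expansion}
$U\in\mathcal P$.
\end{lemma}
\begin{proof}
Let $\mathcal V^\sigma$ consist of those $G$ with $\jb{x'}^\sigma\partial^\beta G\in L^2(\Pi)$ for all $\beta$. Initially $U\in\mathcal V^0$. Suppose that $U\in\mathcal P+\mathcal V^\sigma$. Then $F\in\mathcal P+\mathcal V^s$ for some noninteger $s\geq\sigma+1+\varepsilon/4$.

Away from $k=0$, the function $D\hat U$ is locally in $H^s$, with rapidly decreasing norms. The real zeros of $D$ there form two smooth curves, on which $|\nabla D|\gtrsim1$. Since $\hat U\in L^2$, the trace of $D\hat U$ on these curves is zero. Hardy's inequality then puts $\hat U$ locally in $H^{s-1}$, again with rapidly decreasing norms.

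Near $k=0$, an $H^s$ function is a polynomial plus a remainder $G$ with $|k|^{|\beta|-s}\partial^\beta G\in L^2$ for $|\beta|\le s$. The symbol $\fm$ is a constant plus a convergent series of smooth homogeneous terms of degrees $1,2,\dots$. Multiplication by $\fm$ therefore preserves both the bounds on $G$ and the class of expansions described above.

Thus $U\in\mathcal P+\mathcal V^{\sigma+\varepsilon/4}$. Iterating proves the lemma.
\end{proof}

In particular,
\begin{equation}\label{conormal}
|\partial_{x'}^\beta\partial_z^lU|\lesssim\jb{x'}^{-5/2-|\beta|}.
\end{equation}

\section{Analyticity}\label{sec:analytic}

We call an angle $\alpha$ \emph{admissible} if $|\sin\alpha|\ge\sin28^\circ$. Fix such an angle, let $e=(\cos\alpha,\sin\alpha)$ and $e^\perp=(-\sin\alpha,\cos\alpha)$, and write
\[
x'=\xi e+te^\perp,\qquad k=pe+qe^\perp .
\]
We denote by $G_p(t,z)$ the Fourier transform of $G$ in $\xi$ alone. The goal of this section is the following estimate.

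\begin{proposition}[Analyticity]\label{analytic}
The function $\fM(p)=\int e^{|p||t|}\sup_z|U_p(t,z)|\,dt$ is bounded for $|p|\le2$, and
\[
\int_{|p|\le\Lambda}\fM\,dp\le\exp(C\Lambda^{3.1})\qquad\text{for }\Lambda\ge3 .
\]
\end{proposition}

Since $\alpha+\pi$ is also admissible, it suffices to consider $t>0$.

\subsection{The dispersion relation}
For real $p\ne0$, let $\Sigma_p=\{q:|\im q|\le|p|+\frac14|\re q|\}$. On this set $k\cdot k=p^2+q^2$ has argument at most $105^\circ$ in absolute value.

\begin{lemma}\label{zeros}
In $\Sigma_p$, the function $D$ has exactly two zeros $q_\pm(p)$, which are real and simple. The residues of $\fm$ there are $O(\jb p^{3/2})$, and $\fm$ minus its two principal parts is $O(\jb p^2)$. For small $k$, we have $|D|\gtrsim|\varrho|+|k|^2$.
\end{lemma}
\begin{proof}
Up to sign, a zero has the form $k=(\cosh w,\cosh w\sinh w)$ with $w=a+ib$, $|b|<\pi/2$, and $|\arg k_1|\le105^\circ/4$. The last condition implies $|\tanh a\tan b|\le\frac12$. Now
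\[
\im k=\sin b\,(\sinh a,\ \cosh2a\cos b).
\]
With $y=\sinh^2a$,
\[
\frac{\sinh^2a}{\cosh^22a\,\cos^2b}\le\frac{1+5y}{4(1+2y)^2}\le\frac{25}{96}<\tan^228^\circ .
\]
As $\im k$ is parallel to $e^\perp$, we must have $b=0$. The same inequality with $b=0$ shows that $e^\perp$ is uniformly transverse to both real branches. Each branch thus contributes one simple zero.

Let $k$ be small. The lower bound on $D$ is clear if $|\varrho|\ge2|k|^2$. Otherwise $q/p$ is close to $\pm i$, so $k_1/p$ is close to $e^{\mp i\alpha}$. Then $|\arg k_1^2|\ge55^\circ$ while $|\arg\varrho|\le53^\circ$, and the bound follows.

For $k$ in a compact set not containing $0$, the estimates on $\fm$ hold by continuity. For large $k$ with $|k_1|\gtrsim|k|$, we have $|D|\gtrsim|k|^2$ and can apply \eqref{symbolbound}. Finally, suppose that $k$ is large and $|k_1|\ll|k|$. Then $|\varrho|\sim|k|\sim|p|$. The two factors of $D=(\sqrt\varrho-k_1)(\sqrt\varrho+k_1)$ have $q$-derivatives close to $\pm\sin\alpha$, and their sum has size $|p|^{1/2}$. Hence $|D|\gtrsim|p|^{1/2}\min_\pm|q-q_\pm|$, and \eqref{symbolbound} completes the proof.
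\end{proof}

\subsection{Kernel estimates}
Let $T_p$ be convolution in $t$ with $\Gamma_p(t)=\frac1{2\pi}\int e^{iqt}\fm\,dq$, where the contour passes above $q_\pm$. Because $\hat U$ has no poles, $U_p=T_pF_p$.

Choose $\chi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$, and define
\[
[G]_j=\int\sup_z\Big|\int e^{-iqt}\chi(t-j)G(t,z)\,dt\Big|\,dq\qquad(j\in\mathbb Z).
\]
These local norms satisfy $[GH]_j\lesssim[G]_j\sum_{|i-j|\le1}[H]_i$. Set
\[
g_p(t)=\begin{cases}t^{-2}+t^{-1}\min\{(|p|^3t)^{1/2},(|p|^3t)^{-1/2}\},&|p|\le1,\\
p^2t^{-1}\min\{1,(|p|/t)^{1/2}\},&|p|>1.\end{cases}
\]
Direct integration gives
\begin{equation}\label{gp}
\sum_{n\ge1}g_p(n)\lesssim\jb p^2\log(2+|p|),\qquad\|g_p(n)\|_{L^2(|p|\le K)}\lesssim_Kn^{-7/6}.
\end{equation}

\begin{lemma}[Kernel]\label{kernel}
For $0\le\lambda\le|p|$, we have $[e^{\lambda t}T_pG]_j\lesssim\sum_i\gamma(j-i)[e^{\lambda t}G]_i$, where
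\[
\gamma(n)=g_p(n)e^{-(|p|-\lambda)(n-3)}\quad(n>3),\qquad\gamma(n)=\jb p^2e^{-\lambda(|n|-3)_+}\quad(n\le3).
\]
\end{lemma}
\begin{proof}
For $t\ge1$, move the contour to the upper boundary $q=i|p|+\sigma(\pm1+i/4)$, $\sigma\ge0$, of $\Sigma_p$. There $|\varrho|^2\sim\sigma(\sigma+|p|)$. We may subtract any constant from $\fm$ without changing $\Gamma_p(t)$. By \eqref{symbol}, \eqref{symbolbound}, and Lemma~\ref{zeros},
\begin{alignat*}{2}
\|\fm-\fm'(0)\|\lesssim|p|^{3/2}\sigma^{-1/2}+\sigma,\qquad\|\fm-\fm|_{\sigma=0}\|&\lesssim(\sigma/|p|^3)^{1/2}&\quad&\text{if }|p|\le1,\\
\|\fm-\fm|_{\sigma=0}\|&\lesssim p^2\min\{1,(|p|\sigma)^{1/2}\}&&\text{if }|p|>1.
\end{alignat*}
Integrating against $e^{-|p|t-\sigma t/4}$ gives $\|\Gamma_p(t)\|\lesssim e^{-|p|t}g_p(t)$. For $t\le-1$, we move the contour down instead. This crosses the poles and gives $\|\Gamma_p(t)\|\lesssim\jb p^2$.

The interaction of the $i$th and $j$th pieces involves only the part of the kernel with $|t-(j-i)|<2$. Convolution with an $L^1$ kernel is bounded on our norms, so this settles $|j-i|>3$. For $|j-i|\le3$, note that the principal parts of $\fm$ have kernels of size $\jb p^{3/2}$ supported in $t<0$. The rest of $\fm$ is a multiplier of size $\jb p^2$ on the line $\im q=\lambda$.
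\end{proof}

\subsection{High frequencies}
Lemma~\ref{kernel} loses two derivatives. At high frequencies we replace it with an energy estimate.

Let $\Lambda\ge3$ and $K=C_0\Lambda$, where $C_0$ is a large fixed constant. Let $\mathsf P$ be the projection onto $|p|>K$. Write $h=\mathsf PU$, and let $b$ be the projection of $U$ onto $K/2\le|p|\le2K$. By \eqref{conormal}, all derivatives of $h$ and $b$ decay faster than any power of $t$ in $L^2_{\xi,z}$, uniformly in $K$.

\begin{lemma}[High frequencies]\label{high}
There is $R_0$ with the following property. Let $R\ge\max\{R_0,K\}$, and let $\mu(t)$ vanish for $t\le R$ and satisfy $0\le\mu'\le\Lambda$. If $\|b(t)\|_{L^2_{\xi,z}}\le\mathfrak Be^{-\mu(t)}$ for $t\ge R$, then
\[
\|\partial^\beta h(t)\|_{L^2_{\xi,z}}\le C_{\beta,N}(1+\mathfrak B)\,t^{-N}e^{-0.9\mu(t)}\qquad\text{for }t\ge R
\]
and all $\beta,N$. The constants do not depend on $\Lambda$, $R$, or $\mu$.
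\end{lemma}
\begin{proof}
By truncation we may assume that $\mu$ is bounded. Put $W=e^{0.95\mu}$. On a strip $\Pi'\subset\Pi$ of width $1/\Lambda$ near $t\geq R-1$, the weight $W$ varies by a bounded factor. Interpolation with the rapid decay of $h$ and $b$ gives
\begin{equation}\label{interp}
\|G\|_{H^s(\Pi')}\le C_{s,N,\delta}\,t^{-N}\|G\|_{L^2(\Pi')}^{1-\delta}
\end{equation}
for any $\delta>0$, where $G$ is any component of $h$ or $b$. Powers of $K$ have been absorbed using $t\gtrsim K$.

\emph{Step 1: the good unknown.} Write $(\dot\varphi,\dot u,\dot\eta)=\mathsf P(\varphi,u,\eta)$ and $\ell=U-h$. For large $t$, these functions solve \eqref{system} with $F$ replaced by $2Q(U,h)+E$, where
\[
E=\mathsf PQ(\ell,\ell)-2(1-\mathsf P)Q(\ell,h)+(\mathsf P-2)Q(h,h).
\]
By frequency support, each term of $E$ contains either a factor from the band of $b$ or two factors of $h$.

Multiply $(\dot\varphi,\dot u,\dot\eta)$ by a cutoff rising from $0$ to $1$ on $R-1\le t\le R$. This adds to $E$ terms supported where $W=1$ and bounded in every $H^s(\{z<0\})$. The error in the divergence equation has $|p|>K$, so it can be written as a $\xi$-derivative and included in $E^2$.

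Let $\cJ=I+e_3\otimes\nabla(\zeta\eta)$, $J=\det\cJ$, and $M=J\cJ^{-1}\cJ^{-T}$. Define $\phi=\dot\varphi-\zeta\dot\eta u_3$. Since the physical velocity is irrotational, $\nabla u_3=\cJ^T\partial_zu/J$, and therefore
\begin{equation}\label{udot}
\dot u=\cJ^{-T}(\nabla\phi-E^1)+\zeta\dot\eta\,\partial_zu/J .
\end{equation}
Since it is also divergence free, the linearized flux $\dot u+2Q^2(U,h)+E^2$ equals
\[
M\nabla\phi+E'+\big(\partial_z(\zeta\dot\eta u'),\,-\nabla'\cdot(\zeta\dot\eta u')\big),\qquad E'=E^2-ME^1 .
\]
The last field has zero divergence. Setting $v'=u'|_{z=0}-e_1$ and $V=-v'\cdot\nabla'$, we arrive at
\begin{equation}\label{good}
\begin{gathered}
\nabla\cdot(M\nabla\phi+E')=0\quad\text{in }z<0,\\
(M\nabla\phi+E')_3=\nabla'\cdot(\dot\eta v'),\qquad V\phi=\mathfrak a\dot\eta-E''\quad\text{on }z=0 .
\end{gathered}
\end{equation}
Here $\mathfrak a=1-Vu_3$, and $E''$ is linear in the traces of $E^1$ and $E^3$. The coefficients $M-I$, $v'+e_1$, $\mathfrak a-1$ and their derivatives are $O(t^{-5/2})$.

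Let $\mathsf P_1$ project onto $|p|>K/2$. Then $(1-\mathsf P_1)\phi=-\zeta(1-\mathsf P_1)(\dot\eta u_3)$ has the same structure as $E$. Using $L^2$ norms on the half-space or on its boundary as appropriate, put
\[
\cN=\|W\nabla\phi\|+\|W\dot\eta\|,\qquad\cE=\sum_{|\beta|\le2}\big(\|tW\partial^\beta E\|+\|tW\partial^\beta(1-\mathsf P_1)\phi\|\big).
\]
By \eqref{interp}, with $\delta=0.05$ for $b$ and $\delta=\frac12$ for $h$, and by \eqref{udot},
\begin{equation}\label{errors}
\cE\lesssim1+\mathfrak B+R^{-3}(\cN+\cE).
\end{equation}

\emph{Step 2: the energy identity.} Let $m(t)=\int_0^tW^2$, so that $m\le tW^2$. Test \eqref{good} with $mV\phi$. Integrating by parts along $V$, both in the bulk and on the boundary, gives
\[
\frac{e_1\cdot e^\perp}2\big(\|W\nabla\phi\|^2+\|W\dot\eta\|^2\big)=\int W^2\,\partial_t\phi\,\partial_1\phi\,dx+O(R^{-1}\cN^2+\cE\cN+\cE^2).
\]
As $|e_1\cdot e^\perp|\ge\sin28^\circ$, it follows that
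\begin{equation}\label{energy}
\cN\lesssim\|W\partial_1\phi\|+\cE .
\end{equation}

\emph{Step 3: the derivative along the stream.} Let $\phi_1=W\mathsf P_1\phi$ and $G=(I-M)\nabla\phi-E'$. Then
\[
\Delta\phi_1=\nabla\cdot(W\mathsf P_1G+W'\mathsf P_1\phi\,e^\perp)+W'e^\perp\cdot\mathsf P_1(\nabla\phi-G).
\]
Since $|W'|\le\Lambda W$ and all frequencies exceed $K/2$, the right side has $\dot H^{-1}$ norm $\lesssim(\Lambda/K+R^{-1})\cN+\cE$. The same bound therefore holds for the gradient of the difference between $\phi_1$ and the harmonic extension of its trace.

The $x_1$-derivative of that extension has $L^2$ norm $\lesssim\|\partial_1\phi_1\|_{\dot H^{-1/2}(z=0)}$. On $z=0$,
\[
\partial_1\phi_1=\mathsf P_1\big(W(\mathfrak a\dot\eta-E'')+u'\cdot\nabla'(W\phi)+(VW)\phi\big).
\]
By the trace theorem, the three terms contribute $\lesssim K^{-1/2}\cN$, $R^{-1}\cN$, and $(\Lambda/K)\cN$, up to $O(K\cE)$. Hence
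\[
\|W\partial_1\phi\|\lesssim(K^{-1/2}+R^{-1}+\Lambda/K)\cN+K\cE .
\]
For $C_0$ and $R_0$ large, \eqref{energy} and \eqref{errors} now give $\cN+\cE\lesssim K(1+\mathfrak B)$. By \eqref{udot}, the same bound holds for $\|W\dot u\|$. A final use of \eqref{interp} proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{analytic}}
Define
\[
\lambda(p)=\min\{|p|,\ \Lambda,\ 0.9\Lambda+(3K-|p|)_+\}.
\]
This function is subadditive, because it is $1$-Lipschitz, equals $|p|$ for $|p|\le\Lambda$, and lies in $[0.9\Lambda,\Lambda]$ otherwise. It equals $\Lambda$ on the band of $b$ and $0.9\Lambda$ for $|p|\ge3K$.

\emph{Step 1: finiteness.} In this step constants may depend on $\Lambda$. For $R$ large and $L\ge0$, put
\[
w(t)=\min\{(t-R)_+,L\},\qquad a_j=\big\|e^{\lambda(p)w(j)}[U_p]_j\big\|_{L^2(dp)},\qquad A=\sup_{j\ge R}j^{7/6}a_j .
\]
By \eqref{conormal}, $A$ is finite and continuous in $L$, and $a_j\lesssim\jb j^{-2}$ wherever $w(j)\le1$. Subadditivity and the Cauchy--Schwarz inequality give
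\[
f_i:=\sup_pe^{\lambda(p)w(i)}[F_p]_i\lesssim\sum_{|i'-i|\le1}a_{i'}^2+\jb i^{-4}.
\]
For $|p|\le3K$ we use Lemma~\ref{kernel} with $\lambda=0$, together with \eqref{gp}. For $|p|>3K$ we use Lemma~\ref{high} with $\mu=\Lambda w$. For $j\geq R$ this yields
\[
a_j\lesssim\sum_{i<j}\jb{j-i}^{-7/6}f_i+\sum_{i\ge j}f_i+j^{-2}(1+A).
\]
Hence $A\le C+CR^{-1/6}(A+A^2)$. At $L=0$ we have $A\lesssim R^{-5/6}$. For $R$ large, $A$ therefore remains bounded as $L\to\infty$.

It follows that $e^{\lambda(p)i_+}[F_p]_i\lesssim\jb i^{-7/3}$. Since $\sum\jb i^{1-7/3}<\infty$, Lemma~\ref{kernel} and \eqref{gp} give
\begin{equation}\label{finite}
\sup_{|p|\le3K}\ \sum_je^{\lambda(p)j_+}[U_p]_j\le C_\Lambda .
\end{equation}
Taking $\Lambda=3$ proves the first assertion of the proposition.

\emph{Step 2: growth in $\Lambda$.} Constants are now independent of $\Lambda$. Put
\[
y(p)=\sum_j[e^{\lambda(p)(t-R)}U_p]_j,\qquad\mathcal X(R)=\|y\|_{L^2(2\le|p|\le3K)} .
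\]
By \eqref{finite}, $\mathcal X$ is continuous and tends to $0$ as $R\to\infty$. By \eqref{finite} with $\Lambda=3$, we have $y(p)\lesssim e^{-|p|R}$ for $|p|\le2$. This part of $y$ thus has $L^1$ norm $O(R^{-1})$. Let $R\ge\max\{R_0,K\}$. Lemma~\ref{high} with $\mu=\Lambda(t-R)_+$ shows that the part with $|p|>3K$ has norm $\lesssim R^{-N}(1+\mathcal X)$ in $L^1\cap L^2$, for every $N$.

Split $F$ with a cutoff $\chi_R$ rising from $0$ to $1$ on $R\le t\le R+1/\Lambda$. For $|p|\ge2$, \eqref{conormal} shows that $(1-\chi_R)F_p$ has weighted norm $O(R^{-N})$. In $\chi_RF=\chi_RQ(U,U)$ we distribute the weight over the two factors. By subadditivity, what remains is $\chi_Re^{-\nu(t-R)}$ with $0\le\nu\le2\Lambda$. Its local norms are $O(\log K)$.

If both input frequencies are below $2$ and the output frequency is at least $2$, then one input is at least $1$, and the contribution is $O(e^{-R})$. Lemma~\ref{kernel} with $\lambda=\lambda(p)$, \eqref{gp}, and Young's inequality therefore give
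\[
\mathcal X\lesssim K^2\log^2K\,\big(R^{-1}\mathcal X+K^{1/2}\mathcal X^2+R^{-10}(1+\mathcal X)^2\big).
\]
For $R\ge CK^{2.1}$, the bound $\mathcal X\le R^{-2}$ improves itself to $\mathcal X\le R^{-3}$. It holds for very large $R$, since $\mathcal X$ decays exponentially. By continuity it holds at $R=CK^{2.1}$. Removing the factor $e^{-\lambda(p)R}$ costs $\exp(C\Lambda^{3.1})$. \qed

\section{The far field}\label{sec:far}

\subsection{Angular modes}
We now combine the admissible directions. This step uses decay both upstream and downstream.

\begin{lemma}[Angular modes]\label{modes}
For each $m\in\mathbb Z$ and each $z$,
\[
\int_0^{2\pi}\hat U(\rho\cos\vartheta,\rho\sin\vartheta,z)e^{-im\vartheta}\,d\vartheta=O(\rho^{|m|})\qquad\text{as }\rho\to0 .
\]
\end{lemma}
\begin{proof}
As $U$ is real, we may take $m\ge1$. The admissible angles $\pm28^\circ,\pm69^\circ,\pm111^\circ,\pm152^\circ$ cut the circle into arcs $[\alpha_l,\alpha_{l+1}]$ of length at most $56^\circ$. Let $\beta_l$ be their midpoints, and define
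\[
\Theta_l(\kappa)=\kappa^{-m}\Big(1-\big(1-\exp(-(e^{-i\beta_l}\kappa)^{3.2})\big)^m\Big),\qquad\alpha_l\le\arg\kappa\le\alpha_{l+1}.
\]
Since $3.2\cdot28^\circ<90^\circ$, we have $|\Theta_l|\lesssim|\kappa|^{-m}\exp(-c_0|\kappa|^{3.2})$ for some $c_0>0$. Also $\Theta_l=\kappa^{-m}+O(|\kappa|)$ near $0$.

Fix $l$ and $\re s>m$. For $\alpha\in\{\alpha_l,\alpha_{l+1}\}$, use the coordinates $(p,q)$ attached to $\alpha$ and put
\[
\mathcal M_\alpha(\vartheta)=\cos(\vartheta-\alpha)^{-s}\int_0^\infty\hat U\big(p,\,p\tan(\vartheta-\alpha)\big)\,\Theta_l\Big(\frac{pe^{i\vartheta}}{\cos(\vartheta-\alpha)}\Big)p^{s-1}\,dp .
\]
We consider $\vartheta$ in the half-strip $\alpha_l\le\re\vartheta\le\alpha_{l+1}$, $\im\vartheta\le0$, subject to $|\re\vartheta-\alpha|\le45^\circ$. There $|\im\tan(\vartheta-\alpha)|<1$. Moreover,
\[
\frac{e^{i\vartheta}}{\cos(\vartheta-\alpha)}=\frac{2e^{i\alpha}}{1+e^{-2i(\vartheta-\alpha)}}
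\]
has modulus at least $1$ and argument between $\alpha$ and $\re\vartheta$. By Proposition~\ref{analytic}, $\mathcal M_\alpha$ is holomorphic, continuous up to the boundary, and exponentially small as $\im\vartheta\to-\infty$.

If $\vartheta$ is real or $\re\vartheta=\alpha$, the substitution $p=\rho\cos(\vartheta-\alpha)$ identifies $\mathcal M_\alpha(\vartheta)$ with the Mellin transform in $\rho$ of
\[
H_l(\rho,\vartheta)=\hat U(\rho\cos\vartheta,\rho\sin\vartheta)\,\Theta_l(\rho e^{i\vartheta}).
\]
The two functions $\mathcal M_\alpha$ thus agree on a real interval. Together they define one holomorphic function on the whole half-strip, and its integral around the boundary is zero. By uniqueness of the Mellin transform, the integral of $H_l(\rho,\cdot)$ around the boundary is zero for almost every $\rho$.

Now sum over $l$. The real arcs give $\rho^{-m}$ times the integral in the lemma, up to $O(1)$. Each vertical ray $\vartheta=\alpha_l-iy$ occurs twice, with opposite orientations. Its total contribution is at most
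\[
\int_0^\infty\fM(\rho\cosh y)\,\big|\Theta_l-\Theta_{l-1}\big|(\rho e^{y+i\alpha_l})\,dy .
\]
By Proposition~\ref{analytic} and the two bounds on $\Theta_l$, this is $O(1)$ for $\rho\le1$.
\end{proof}

Put $X=x_1+ix_2$, $Y=x_1-ix_2$, and $\tau=\log(XY)$. Let $\mathcal A$ be the algebra of formal series in the monomials
\[
X^{-a}Y^{-b}\tau^l,\qquad a,b\in\tfrac12\mathbb Z,\quad a-b\in\mathbb Z,\quad a,b\ge1,
\]
with finitely many $l$ for each $(a,b)$. By Lemma~\ref{modes}, a term $r^{-j-2}(\log r)^le^{im\arg x'}$ can occur in the expansion of $U$ only if $|m|\le j$. This says exactly that the expansion lies in $\mathcal A$.

\subsection{Logarithmic terms}
We return to the physical potential $\varphi$. At $z=-d$, the expansion of $\nabla\varphi$ lies in $\mathcal A$. Hence so do those of $\varphi$ and, by Laplace's equation, of all its $z$-derivatives. Let $\Phi$ be the resulting formal Taylor series in $z$, and put
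\[
\psi=\Phi|_{z=0}\in\mathcal A,\qquad\nu=\partial_z\Phi|_{z=0}\in\mathcal A .
\]
By \eqref{conormal} and harmonicity, $\partial^\beta\varphi=O(r^{-3/2-|\beta|})$ for $-d\le z\le\eta$. Taylor's theorem then shows that $\Phi$ is the asymptotic expansion of $\varphi$ up to the free surface. We shall prove that $\psi=\nu=0$.

Differentiating Bernoulli's law along the flow gives
\[
\Phi_z+\partial_1^2\Phi-\partial_1|\nabla\Phi|^2+\tfrac12\nabla\Phi\cdot\nabla|\nabla\Phi|^2=0\quad\text{at }z=\eta,\qquad\eta=\partial_1\Phi-\tfrac12|\nabla\Phi|^2 .
\]
Expanding about $z=0$ and using $\Phi_{zz}=-\Delta'\Phi$, we obtain
\begin{equation}\label{formal}
\nu+\partial_1^2\psi=\mathsf N:=\partial_1(|\nabla'\psi|^2+\nu^2)+\partial_1\psi\,(\Delta'\psi-\partial_1^2\nu)+\cdots,
\end{equation}
where the omitted terms are cubic or higher. Note that $\partial_1=\partial_X+\partial_Y$, $\Delta'=4\partial_X\partial_Y$, and $|\nabla'\psi|^2=4\psi_X\psi_Y$.

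A second relation comes from the fact that $\partial_z=|\nabla'|$ at $z=-d$. Define
\[
\cH(X^{-a}Y^{-b})=\frac{\Gamma(a+\frac12)\Gamma(b+\frac12)}{\Gamma(a)\Gamma(b)}X^{-a-1/2}Y^{-b-1/2},
\]
and extend $\cH$ to logarithms by differentiating in the exponents. Then $\cH^2=\partial_X\partial_Y$. The classical formula for the Fourier transform of $r^{-s}e^{im\arg x'}$, combined with the reflection formula, gives
\[
|\nabla'|(X^{-a}Y^{-b})=2\cot(\pi b)\,\cH(X^{-a}Y^{-b}).
\]
The Mellin transforms of the angular modes of $\varphi(\cdot,-d)$ and $\varphi_z(\cdot,-d)$ are therefore related by this multiplier.

We clear the denominator $\sin\pi b$ and compare principal parts, on which $b$ acts as $b-\partial_\tau$. Let the subscripts $\mathrm i$ and $\mathrm h$ denote the parts of a series with integer and half-integer exponents, and let $\mathsf T=\tan(\pi\partial_\tau)$. The result is
\begin{equation}\label{dn}
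\nu_{\mathrm i}=2\cH\mathsf T\psi_{\mathrm h},\qquad\mathsf T\nu_{\mathrm h}=-2\cH\psi_{\mathrm i}.
\end{equation}
This holds at first for each pair $(\partial_z^j\varphi,\partial_z^{j+1}\varphi)$ at $z=-d$, and then for $(\psi,\nu)$ by Taylor expansion. Combining \eqref{formal} and \eqref{dn},
\begin{equation}\label{logeq}
(\Delta'+\partial_1^4)\mathsf T\psi_{\mathrm h}=2\cH\mathsf N_{\mathrm i}+\partial_1^2\mathsf T\mathsf N_{\mathrm h}.
\end{equation}

\begin{proposition}[Vanishing of the expansion]\label{flat}
All derivatives of $U$ decay faster than any power of $r$.
\end{proposition}
\begin{proof}
Suppose that $(\psi,\nu)\ne0$. Assign to $X^{-a}Y^{-b}\tau^l$ the \emph{weight} $a+3b$. Let $w$ be the largest number such that all terms of $\psi$ have weight at least $w$ and all terms of $\nu$ have weight at least $w+2$.

The operators $\partial_X$, $\partial_z$, $\partial_Y$, and $\cH$ raise the weight by $1$, $2$, $3$, and $2$. An inner product of two gradients raises it by $4$. Each factor $\eta\partial_z$ raises it by at least $w+3$. Hence the terms of degree $n$ in $\mathsf N$ have weight at least $n(w+3)-1$.

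Define the \emph{reduced weight} of the same monomial to be $a+3b-l(w+3)$. We claim that
\[
\psi_{\mathrm h},\quad\nu_{\mathrm h},\quad\psi_{\mathrm i},\quad\nu_{\mathrm i}\qquad\text{have reduced weights at least}\qquad w,\quad w+2,\quad2w+3,\quad2w+5 .
\]
We argue by induction on the weight. Suppose that the claim holds below weight $w'$ in $\psi$ and below weight $w'+2$ in $\nu$. Then the terms of $\mathsf N$ of weight at most $w'+2$ have reduced weight at least $2w+5$.

The part of $\Delta'+\partial_1^4$ of lowest weight is $4\partial_X\partial_Y+\partial_X^4$. It is injective on finite sums of our monomials, and it preserves their degree in $\tau$. By \eqref{logeq}, the terms of weight $w'$ in $\mathsf T\psi_{\mathrm h}$ have reduced weight at least $2w+3$. Since $\mathsf T$ lowers the degree in $\tau$ by exactly one, the claim follows for $\psi_{\mathrm h}$. The other three bounds follow from \eqref{formal} and \eqref{dn}.

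Let $\Psi=\sum_{n\ge1}\tau^{n-1}\psi_n$ be the part of $\psi_{\mathrm h}$ of reduced weight exactly $w$. The corresponding part of $\nu_{\mathrm h}$ is $-\Psi_{XX}$, so $\psi_1\neq0$ by the definition of $w$. Here and below, $\partial_X$, $\partial_Y$, and $\cH$ treat $\tau$ as a constant, because their action on $\tau$ raises the reduced weight further.

Put $\DX=-\partial_X$ and $\DY=-4\partial_Y$. The part of $\mathsf N_{\mathrm i}$ of reduced weight $2w+5$ is
\begin{multline*}
\partial_X(4\Psi_X\Psi_Y+\Psi_{XX}^2)+\Psi_X(4\Psi_{XY}+\Psi_{XXXX})\\
=-\tfrac12(\DY+\DX^3)(\DX\Psi)^2-\DX\big(\DX\Psi\,\DY\Psi-\tfrac12(\DX^2\Psi)^2\big).
\end{multline*}
By \eqref{logeq}, $2\cH$ applied to this expression equals $\pi\DX(\DY+\DX^3)\partial_\tau\Psi$. After multiplying $\Psi$ by a constant, we can write this identity as
\begin{equation}\label{top}
\begin{aligned}
\DX\partial_\tau\Psi&=\cH\big(\tfrac12(\DX\Psi)^2+\DX Z\big),\\
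(\DY+\DX^3)Z&=\DX\Psi\,\DY\Psi-\tfrac12(\DX^2\Psi)^2 .
\end{aligned}
\end{equation}
The first equation defines $Z=\sum_{n\ge2}\tau^{n-2}Z_n$, and each $Z_n$ is a polynomial in $1/X$ and $1/Y$. Lemma~\ref{algebra} shows that \eqref{top} forces $\psi_1=0$. This contradiction proves that $\Phi=0$, and hence that the expansion of $U$ vanishes.
\end{proof}

\section{Nonexistence}\label{sec:nonexistence}

\subsection{Rapidly decaying flows}

\begin{lemma}[Exponential decay]\label{exp}
There is $\delta>0$ such that $|U|\lesssim e^{-\delta r}$.
\end{lemma}
\begin{proof}
Every direction is within $28^\circ$ of $e^\perp$ for one of the eight angles used in Lemma~\ref{modes}. It thus suffices to fix such an angle and consider $x'$ in the cone $t>0.88\,r$. All constants below are independent of the integer $N$.

\emph{Step 1: the kernel.} For $t\ge1$, let $\Gamma(x')=\frac1{2\pi}\int e^{ip\xi}\Gamma_p(t)\,dp$. Let $\delta_0>0$ be small. We deform the contours of Lemma~\ref{kernel} so that the part below height $\im q=\delta_0$ lies on the wedge
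\[
\im q=0.98|p|+50|\re q| .
\]
No poles are crossed. Indeed, the region swept out either lies in $\Sigma_p$, or has $|k|\lesssim\delta_0$ and $|\varrho|\gtrsim|k|$.

Write points of the wedge as $k=\sigma\omega$ with $\sigma=\im q$. Then $\omega$ ranges over a compact set on which $\im\omega=e^\perp$ and $|\omega\cdot y|\le1.05|y|$ for all $y\in\R^2$. For a finite complex measure $d\omega$ on this set,
\[
\Gamma(x')=\iint_0^{\delta_0}e^{i\sigma\omega\cdot x'}\fm(\sigma\omega)\,\sigma\,d\sigma\,d\omega+O(e^{-\delta_0t}).
\]
If $\delta_0$ is small enough, then $\fm(\sigma\omega)=\sum\fm_j(\omega)\sigma^j$ with $\|\fm_j\|\lesssim(2\delta_0)^{-j}$. Hence
\[
\Gamma=\Gamma^N+O\big((CN/t)^N\big),\qquad\Gamma^N(x')=\sum_{j<N}(j+1)!\int\fm_j(\omega)(-i\omega\cdot x')^{-j-2}\,d\omega .
\]

\emph{Step 2: moments.} For $C_1$ large, the function $s\mapsto\Gamma^N(x'/s-y)$ is holomorphic and uniformly bounded in the disc $|s|\le t/(1.1\jb y+C_1N)$. Let $\Theta(x',y)$ be its Taylor polynomial of degree $N-1$, evaluated at $s=1$. This is a sum of functions homogeneous in $x'$ of degrees greater than $-N$.

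Put $\kappa=(1.2\jb y+C_2N)/t$ with $C_2\gg C_1$. Cauchy's estimates give
\[
\|\Gamma(x'-y)-\Theta\|\lesssim\kappa^N\quad\text{if }\kappa\le1.05,\qquad\|\Theta\|\lesssim\kappa^N\quad\text{if }\kappa\ge1 .
\]
Split $F(y)$ smoothly across $1\le\kappa\le1.05$. For the outer piece, Lemma~\ref{kernel} with $\lambda=0$ bounds the response by the $L^1$ norm of $|F|_8:=\sum_{|\beta|\le8}\sup_z|\partial_{y}^\beta F|$ over $\{\kappa\ge1\}$. Therefore
\[
\Big|U(x')-\int\Theta(x',y)F(y)\,dy\Big|\lesssim t^{-N}\int(1.2\jb y+C_2N)^N|F|_8\,dy .
\]
The integral on the left is a sum of homogeneous functions of degrees greater than $-N$. By Proposition~\ref{flat} it is $O(t^{-N})$, so it vanishes.

\emph{Step 3: iteration.} Let $L_N=\sup\jb{x'}|U|^{1/N}$, which is finite. Outside the support of $S$, interpolation and Proposition~\ref{flat} give
\[
|F|_8(y)\lesssim\jb y^{-3}\sup_{|y'-y|\le1,\,z}|U(y',z)|^{1.8}.
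\]
Since $1.2/0.88<1.4$, Step 2 yields
\[
L_N\le1.4\,L_{\lceil N/1.8\rceil}+CN\qquad\text{for large }N .
\]
As $1.4<1.8$, induction gives $L_N\lesssim N$. Thus $|U|\le(CN/\jb{x'})^N$ for every $N$, which is the desired bound.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{exp}, the function $\hat u(k,-d)$ is holomorphic near $\R^2$. For real $k$ it satisfies $ik_1\hat u_3=|k|\hat u_1$. Since $|k|$ is not meromorphic at the origin, $\hat u_1$ and $\hat u_3$ vanish identically. Thus $u=0$ for $z\le-d$. Being harmonic, $u$ vanishes throughout the fluid outside a ball. Bernoulli's law then gives $\eta=0$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solitary}]
Take $c=e_1$. Outside a large ball, $|u|\le\frac1{10}$ and $|\nabla u|\lesssim|x|^{-1-\varepsilon/2}$. Start from a point far outside this ball and follow its streamline in the direction of increasing $|x_1|$. It escapes to infinity at a linear rate without entering the ball. Along it, the vorticity $\omega$ solves the linear equation $(u-c)\cdot\nabla\omega=\omega\cdot\nabla u$, whose coefficient is integrable. Since $\omega\to0$ at infinity, $\omega$ vanishes on the streamline.

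The vorticity thus has compact support. Bernoulli's law holds outside a ball, and the flux condition follows from the divergence theorem. By Theorem~\ref{main}, $u$ has compact support.

Suppose that $u\not\equiv0$, and let $s$ be the maximum of $x_1$ on its support. For small $\delta>0$, we have $|u|<\frac12$ on the connected set $\Omega'=\Omega\cap\{x_1>s-\delta\}$. The backward flow of $u-c$ carries any loop in $\Omega'$ into $\{x_1>s\}$, where $u=0$. By Kelvin's circulation theorem, $u$ is irrotational in $\Omega'$, and hence harmonic there. It vanishes on an open subset, so it vanishes on $\Omega'$. This contradicts the choice of $s$. Thus $u\equiv0$, the pressure is hydrostatic, and $\eta\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ships}]
By hypothesis, $\int_\Omega(u-c)\cdot\nabla G\,dx=0$ for all $G\in C_c^\infty(\R^3)$. This implies the flux condition. By Theorem~\ref{main}, $u=0$ and $\Omega$ coincides with $\{z<0\}$ outside a ball. Since $u$ is harmonic and $\Omega$ is connected, $u\equiv0$.

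The weak formulation now says that $c\cdot\nabla\mathbf 1_\Omega=0$. Thus $\Omega$ is invariant under translations in the direction of $c$, and so $\Omega=\{z<0\}$.
\end{proof}

\appendix
\section{The equations for the highest logarithms}\label{app}

\begin{lemma}\label{algebra}
Let $\Psi=\sum_{n\ge1}\tau^{n-1}\psi_n$ and $Z=\sum_{n\ge2}\tau^{n-2}Z_n$ solve \eqref{top}. Suppose that each $\psi_n$ is a complex linear combination of monomials $X^{-a}Y^{-b}$ with $a,b\in\{\frac32,\frac52,\dots\}$ and $a+3b=n(w+3)-3$, and that each $Z_n$ is a polynomial in $1/X$ and $1/Y$ divisible by $1/(XY)$. Then $\psi_1=0$.
\end{lemma}

The second equation in \eqref{top} can be solved for the coefficients of $Z_n$ starting from either end. We show that one direction gives at most exponential growth in $n$, while the other gives factorial growth.

\begin{proof}
Suppose that $\psi_1\ne0$, and let $X^{-a_1}Y^{-b_1}$ be its monomial with the largest $b$. Replacing $(\psi_n,Z_n)$ by $s^n(\psi_n,Z_n)$, we may assume that its coefficient is $1$. Put $A_1=a_1+\frac32\ge3$ and $B_1=b_1+\frac12\ge2$. To an index $(n,j)$ associate
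\[
A=nA_1+3j,\qquad B=nB_1-j,\qquad a=A-\tfrac32,\qquad b=B-\tfrac12 ,
\]
and write
\[
\psi_n=\sum_j(-4)^{-j}\psi_{n,j}X^{-a}Y^{-b},\qquad Z_n=\sum_j(-4)^{-j}z_{n,j}X^{2-A}Y^{1-B}.
\]
Comparing extreme terms in \eqref{top} shows inductively that only $0\le j\le n(B_1-2)$ occur. We work in the larger range $0\le j\le nJ$, where $J=B_1-1$. In this range $A$ and $B$ are comparable to $n$.

\emph{Step 1: the recursion.} Define
\[
h=\frac{\Gamma(A-\frac12)\Gamma(B-\frac12)}{(n-1)\,a\,\Gamma(A-1)\Gamma(B-1)},\qquad v_{n,j}=h(A-2)z_{n,j}.
\]
Let $\sum_j$ denote a sum over pairs of indices $(n',j')$, $(n'',j'')$ with $n'+n''=n$ and $j'+j''=j$. We use primes for the associated quantities. For $n\ge2$, the system \eqref{top} becomes
\begin{equation}\label{rec}
\begin{aligned}
\psi_{n,j}&=v_{n,j}+\textstyle\sum_jT_1\psi'\psi'',\\
v_{n,j}&=G_{n,j}v_{n,j-1}+\textstyle\sum_jT_2\psi'\psi''+\sum_{j-1}T_3\psi'\psi'',
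\end{aligned}
\end{equation}
where $v_{n,-1}=0$ and
\begin{gather*}
T_1=\frac{h\,a'a''}2,\qquad T_2=\frac{h(A-2)\,a'b''}{B-1},\qquad T_3=\frac{h(A-2)\,a'(a'+1)a''(a''+1)}{2(B-1)},\\
G_{n,j}=\frac{h_{n,j}}{h_{n,j-1}}\,\frac{(A-2)(A-3)(A-4)}{B-1}\qquad(j\geq1).
\end{gather*}
All of these coefficients are positive. By Stirling's formula,
\[
G\sim n^2,\qquad T_1,T_2\sim n'n''/n,\qquad T_3\sim(n'n'')^2/n .
\]
In particular $\psi_{n,0}\ge v_{n,0}\gtrsim\psi_{n-1,0}$, so that $v_{n,0}\ge c_1^n$ for some $c_1>0$.

\emph{Step 2: the upper bound.} Let $\|\cdot\|$ be the $\ell^1$ norm in $j$. Solve the second equation in \eqref{rec} for $v_{n,j-1}$ and sum over $1\le j\le nJ$. Since $v_{n,nJ}=0$, we obtain for large $n$
\[
n\|v_n\|+n\|\psi_n\|\lesssim\sum_{n'+n''=n}n'\|\psi_{n'}\|\;n''\|\psi_{n''}\| .
\]
Comparison with the Catalan numbers gives
\begin{equation}\label{upper}
\|v_n\|+\|\psi_n\|\le C_1^n .
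\end{equation}

\emph{Step 3: positive comparison sequences.} Let $\kappa>0$ be small, depending only on $A_1$ and $B_1$. We call $\{j\le\kappa n\}$ the \emph{cone}. For a large constant $M$, set
\[
\mu(n,j)=Mn^{1.9}e^{4j/n}.
\]
Define $(\psi^0,v^0)$ and $(\psi^+,v^+)$ by the initial value $1$ at $(1,0)$ and by the recursion \eqref{rec} in the cone. Outside the cone, put
\[
\psi^0_{n,j}=0,\qquad\psi^+_{n,j}=\mu(n,j)\psi^+_{n,j-1}.
\]
These sequences are nonnegative. For $n\geq2$ we have, in the cone,
\begin{equation}\label{lower}
\psi^+_{n,j}\ge v^+_{n,j}\ge(c_2n^2)^jc_1^n
\end{equation}
for some $c_2>0$. By \eqref{upper} and \eqref{lower}, we can choose $M$ so that $|\psi_{n,j}|\le\psi^+_{n,j}$ outside the cone. Positivity of the coefficients and induction then give
\begin{equation}\label{majorant}
|\psi-\psi^0|\le\psi^+-\psi^0\quad\text{everywhere},\qquad|v-v^0|\le v^+-v^0\quad\text{in the cone}.
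\end{equation}

\emph{Step 4: the two sequences are close.} We claim that
\begin{equation}\label{shift}
\psi^+_{n,j}-\psi^0_{n,j}\le\mu(n,j)\psi^+_{n,j-1},\qquad v^+_{n,j}-v^0_{n,j}\le\mu(n,j)v^+_{n,j-1}.
\end{equation}
The second inequality is asserted only in the cone, and both right sides are zero when $j=0$. The claim is immediate for $j=0$ and outside the cone. Let $1\le j\le\kappa n$, so that $n\ge1/\kappa$ is large, and argue by induction.

Bound the difference of each product in \eqref{rec} by changing one factor at a time, and apply \eqref{shift} to that factor. We then compare, term by term, with the recursion at $(n,j-1)$. It suffices to prove two inequalities. The first is
\[
G_{n,j}\,\mu(n,j-1)\le G_{n,j-1}\,\mu(n,j)\qquad(j\geq2).
\]
It holds because $G_{n,j}/G_{n,j-1}=1+9/A+1/B+O(n^{-2})\le e^{4/n}$. The second is
\begin{equation}\label{key}
\mu(n',j'+1)\,T'+\mu(n'',j''+1)\,T''\le\mu(n,j)\,T .
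\end{equation}
Here $T$ is any of the coefficients $T_1,T_2,T_3$ in the recursion at $(n,j-1)$. The coefficients $T'$ and $T''$ are the corresponding ones at $(n,j)$, with $j'$ or $j''$ increased by one. A term is omitted if its index leaves the range.

To prove \eqref{key}, relabel the factors so that $x=n'/n\le\frac12$. Let $x_0>0$ be small, depending only on $A_1$ and $B_1$, and take $\kappa\ll x_0$.

Suppose first that $x\le x_0$. The ratio $T'/T$ is bounded and $j'+1\le n'J$. So the first term of \eqref{key}, divided by the right side, is $O(x^{1.9})$ and hence at most $x/100$. For the second term, set $l=1$ for $T_1,T_2$ and $l=2$ for $T_3$. Stirling's formula, with $A_1\ge3$ and $B_1\ge2$, gives
\[
\frac{T''}T\le1+\frac3{2A}+\frac1{2B}+\frac{3l}{a''}+O(n^{-2})\le1+\frac{l+0.8}n .
\]
Also $j''+1\le j-l+1$, so that
\[
\frac{\mu(n'',j''+1)}{\mu(n,j)}\le(1-x)^{1.9}\,e^{8\kappa x-4(l-1)/n}.
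\]
Since $1/n\le x$, the product of these two ratios is at most $e^{-(0.1-8\kappa)x}\le1-x/100$. This proves \eqref{key} for $x\le x_0$.

If $x\ge x_0$, then the left side of \eqref{key} divided by the right side is at most
\[
\big(x^{1.9}+(1-x)^{1.9}\big)\big(1+O(\kappa/x_0)\big).
\]
This is less than $1$ once $\kappa$ is small enough. The choices of $x_0$ and $\kappa$ do not depend on $M$, so \eqref{shift} is proved.

\emph{Step 5: conclusion.} Take $j=\lfloor\kappa n\rfloor$ with $n$ large. Then $\mu(n,j)=O(n^{1.9})$, whereas $G_{n,j}\sim n^2$. By \eqref{majorant}, \eqref{shift}, and \eqref{lower},
\[
\re v_{n,j}\ge v^+_{n,j}-2(v^+_{n,j}-v^0_{n,j})\ge\big(G_{n,j}-2\mu(n,j)\big)v^+_{n,j-1}\ge\tfrac12(c_2n^2)^{\lfloor\kappa n\rfloor}c_1^n .
\]
This contradicts \eqref{upper}.
\end{proof}

\end{document}
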